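\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spow}[1]{^{\langle #1\rangle}}

\title{Locally Euclidean Metrics Are Almost Euclidean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that if every $k$ points of an $n$-point metric space embed isometrically into Euclidean space, and $k\ge\log^2 n$, then the whole space embeds with distortion $O(\sqrt{\log n/\log k})$.
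The bound is optimal, and so settles the isometric case of the local-versus-global problem \cite{ALNRRV,CMM} for Euclidean space throughout this range of $k$.
For $k=n^\alpha$ the distortion is a constant, which tends to $1$ as $\alpha\to1$.
The previous upper bound, $O(\log(n/k))$, is for $k\le n^{0.99}$ no better than the bound that holds for arbitrary metrics.

We also show that if every $n^\alpha$ points embed isometrically into $\ell_1$, then the whole space embeds into $\ell_2$, and hence into $\ell_1$, with distortion $O_\alpha(\sqrt{\log n})$.
It follows that the degree-$n^\alpha$ Sherali-Adams linear program approximates Sparsest Cut with general demands within $O_\alpha(\sqrt{\log n})$, as the Goemans-Linial semidefinite program does.

The proof extends the local-to-global argument of Hopkins, Schramm and Trevisan \cite{HST} from random walks to heat flow on graphs with some negative edge weights.
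\end{abstract}

\section{Introduction}

In the local-versus-global problem for metric spaces, we are told that every $k$ points of an $n$-point metric space embed well into some target space, and are asked how well all $n$ points embed.
We call a metric \emph{$k$-locally Euclidean} if each subset of at most $k$ points is isometric to a subset of Euclidean space.
We write $c_2(X)$ for the least distortion of an embedding of $X$ into Euclidean space.

When the dimension is fixed, the problem has a classical answer: by Menger's theorem, a metric embeds isometrically into $\R^m$ as soon as all its $(m+3)$-point subsets do.
Without a bound on the dimension no exact statement is possible.
The benchmark is then Bourgain's theorem \cite{Bou}, which gives $c_2(X)=O(\log n)$ with no local assumption at all.

The quantitative question was raised by Arora, Lov\'asz, Newman, Rabani, Rabinovich and Vempala \cite{ALNRRV}.
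Their motivation was that $k$ rounds of a lift-and-project hierarchy for a cut problem produce a metric whose $k$-point subsets embed isometrically into $\ell_1$.
Charikar, Makarychev and Makarychev \cite{CMM} proved that local distortion $D$ into $\ell_p$ implies global distortion $O(D\log(n/k))$.
For $\ell_1$ they showed that this is tight whenever $D$ is bounded away from $1$.

The isometric case $D=1$, which is the one that hierarchies produce, was left with a wide gap.
Here the lower bound of \cite{CMM} for $\ell_1$ is $\Omega(\log n/(\log k+\log\log n))$, and their construction gives the square root of this quantity for Euclidean space.
At $k=\sqrt n$, say, the lower bounds are constant, while the upper bound is Bourgain's.
To our knowledge it was not known, for either target space, whether exact embeddability of all subsets of size $n^{0.99}$ improves on $O(\log n)$ at all.

A reason to expect an improvement comes from Max-Cut.
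Building on O'Donnell and Schramm \cite{OS}, Hopkins, Schramm and Trevisan \cite{HST} showed that positive semidefiniteness on sets of size $n^\alpha$ is enough to carry correlation along random walks of logarithmic length.
They used this to beat the approximation ratio $\frac12$ with linear programs of subexponential size.
Their argument controls an average over the edges of one graph, up to an additive error, and it discards most edges when partitioning the graph.
An embedding must control every pair of points, at every distance scale, up to a multiplicative error.

In this paper we close the gap for Euclidean space.
The main technical step is a local-to-global inequality (Proposition~\ref{prop:compare}) that applies to an arbitrary pair of weighted graphs, with no assumption on their spectra or on the range of their weights.

\subsection{Our Results}

\begin{theorem}[Main Result for Euclidean Space]\label{thm:main}
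Let $\log^2 n\le k\le n$.
Every $k$-locally Euclidean metric space $X$ on $n$ points satisfies
\[
c_2(X)=O\left(\sqrt{\frac{\log n}{\log k}}\right),
\]
and some such space attains this bound up to a constant factor.
For every $4\le k\le n$ we also have $c_2(X)=O\big(\sqrt{\log n}+(\log n)/\sqrt k\big)$.
\end{theorem}

The upper bounds are our contribution.
The matching example is essentially that of \cite{CMM}, and we analyze it in Appendix~\ref{app:lower}.
The last sentence of the theorem shows that Bourgain's bound improves as soon as $k\to\infty$.
For polynomial $k$ we obtain an explicit constant.

\begin{theorem}[Subsets of Polynomial Size]\label{thm:poly}
Fix $\alpha\in(0,1)$.
Every $n^\alpha$-locally Euclidean metric space $X$ on $n$ points satisfies
\[
c_2(X)^2\le\frac{1+(1-\alpha)^2}{1-(1-\alpha)^2}+o(1)\qquad\text{as } n\to\infty.
\]
\end{theorem}

For example, if all subsets of size $\sqrt n$ are Euclidean, then for large $n$ the distortion is below $1.3$.

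The results extend to $\ell_1$ through a theorem of Chang, Naor and Ren \cite{CNR}.
A metric $d$ has \emph{negative type} if $\sqrt d$ is Euclidean.
Every subset of $\ell_1$ has negative type.

\begin{theorem}[Main Result for $\ell_1$]\label{thm:l1}
Fix $\alpha\in(0,1)$.
Suppose that every subset of at most $n^\alpha$ points of an $n$-point metric space $X$ embeds isometrically into $\ell_1$, or more generally has negative type.
Then $X$ embeds into $\ell_2$, and hence into $\ell_1$, with distortion $O_\alpha(\sqrt{\log n})$.
\end{theorem}

For the target $\ell_2$ this is optimal, because of the Hamming cube \cite{Enf}.
Under the negative type hypothesis it is also optimal for the target $\ell_1$ \cite{NY}.
The theorem separates the isometric case from the case of local distortion $1.01$, where the answer for $\ell_1$ is $\Theta_\alpha(\log n)$ \cite{CMM}.

\begin{theorem}[Linear Programs for Sparsest Cut]\label{thm:sc}
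For every $\alpha\in(0,1)$, the degree-$n^\alpha$ Sherali-Adams relaxation of Sparsest Cut with general demands has integrality gap $O_\alpha(\sqrt{\log n})$.
\end{theorem}

The best previous bound that we know for this relaxation is the $O(\log n)$ of the basic linear program \cite{LR,LLR,AR}.
The improvements toward $O(\sqrt{\log n})$ in \cite{ARV,ALN,CNR} all use a semidefinite program.

\subsection{Overview of the proof of our results}

\paragraph{Distortion compares two graphs.}
For a weighted graph $G$ on the points of $X$, let $L_G$ be its Laplacian and let $\cost(L_G)$ be the weighted sum of its squared edge lengths.
By duality \cite{LLR}, it suffices to show that $L_H\preceq\theta L_G$ implies $\cost(L_H)=O(\cost(L_G))$, for $\theta$ of order $\log k/\log n$.
In a Euclidean space we would write the positive semidefinite matrix $M=L_G-L_H$ as a sum of squares $aa^\top$, and note that each square has nonnegative cost.
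In a $k$-locally Euclidean space, we may use this fact only for vectors $a$ supported on $k$ points.

\paragraph{Sampling a square.}
The argument of \cite{OS,HST} samples a few vertices from a random walk, attaches signs to them, and evaluates a positive semidefinite matrix on the sample.
The diagonal terms are then a lower-order error.
We do the same with the edges of a flow.
If $a$ is the boundary of a flow of total length $\ell$, this shows that $aa^\top$ has cost at least $-O(\ell^2/k)$.
So we need a sum-of-squares decomposition of $M$ into boundaries of short flows.

\paragraph{Heat flow with negative weights.}
In \cite{HST}, each doubling of the walk length uses one such family of squares.
The continuous form of this process is the identity $M=2\int_0^\infty(Me^{-tM})^2\,dt$.
If $H$ is empty, then $e^{-tM}$ is a random walk.
Otherwise it has negative entries, and there is no evident bound on the $\ell_1$ norms of its rows.

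We show that it is still a contraction of $L_p$, for $p=1+O(\theta)$.
Indeed, the rate at which each of the two graphs dissipates $\|h\|_p^p$ is comparable to its Laplacian form evaluated at the \emph{same} function $\sgn(h)|h|^{p/2}$.
The hypothesis $L_H\preceq\theta L_G$ applies to that function.
Passing from $L_p$ to $L_1$ loses a factor $n^{O(\theta)}$, which the sample size $k$ absorbs.

\paragraph{Treating all scales at once.}
The weights and distances may span exponentially many orders of magnitude, so we cannot afford an error for each time scale.
We run the heat flow with respect to the measure that gives each point its share of the total cost.
The squared length of the flow at time $t$ is then bounded by a multiple of the dissipation rate at time $t$, and the errors integrate to a multiple of the initial norm.

\subsection{Discussion}

We take two things from \cite{OS,HST}.
One is the use of signed samples to turn local positivity into approximate global positivity.
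The other is the observation that locality $n^\alpha$ can pay for a polynomially large loss along a long walk.
Our $L_p$ estimate takes the place of their spectral assumptions and of the graph partitioning in \cite{HST}.
The sampling step is also an instance of Maurey's empirical method \cite{Pis}.
Kothari and Lin \cite{KL} recently used local positive semidefiniteness to prove an approximate Cauchy-Schwarz inequality for Sherali-Adams solutions.

The analytic ingredients have precedents as well.
The lower bound in Claim~\ref{claim:scalar} is the Stroock-Varopoulos inequality \cite{Str,Var}.
Two-sided versions are used to control perturbations of Markov semigroups \cite{LS}, and the resulting tradeoff between $p$ and the size of the perturbation is in the spirit of Meyers' estimate \cite{Mey}.
Bounding the length of a flow by Cauchy-Schwarz and a potential function resembles the proofs that electrical flows are localized \cite{SRS}, particularly the proof by heat flow and entropy \cite{GNS}.

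\paragraph{Open Problems}
\begin{enumerate}
\item \emph{Very small subsets?} For constant $k$, our upper and lower bounds are still far apart. Is the distortion at most $(\log n)^{1/2+o_k(1)}$?
\item \emph{The exact constant?} We do not claim that the constant in Theorem~\ref{thm:poly} is optimal, only that its order $1/\alpha$ is.
\item \emph{From $\ell_1$ to $\ell_1$?} Theorem~\ref{thm:l1} narrows the gap in this case but does not close it. Does an isometric $\ell_1$ hypothesis on $n^\alpha$ points give distortion $o(\sqrt{\log n})$ into $\ell_1$?
\end{enumerate}

\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:euclid} proves the upper bounds of Theorems~\ref{thm:main} and~\ref{thm:poly}, and Section~\ref{sec:l1} proves Theorems~\ref{thm:l1} and~\ref{thm:sc}.
Appendix~\ref{app:lower} contains the lower bound.

\section{Preliminaries}\label{sec:prelim}

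Throughout, $(X,d)$ is a metric space with $n$ points, and logarithms are natural.

\subsection{Graphs}

A graph $G$ on $X$ assigns a weight $G_e\ge0$ to every pair $e=\{u,v\}$ of distinct points.
We orient each pair arbitrarily, and write $\chi_e=\one_u-\one_v$ and $d_e=d(u,v)$.

\begin{definition}[Laplacian and Energy]
The Laplacian of $G$ is $L_G=\sum_e G_e\chi_e\chi_e^\top$.
The energy of $h\in\R^X$ is $\cE_G(h)=h^\top L_Gh=\sum_{e=\{u,v\}}G_e(h(u)-h(v))^2$.
\end{definition}

For a probability measure $\pi$ on $X$, let $\|h\|_p^p=\sum_u\pi(u)|h(u)|^p$.
For $s\in\R$ and $q>0$, let $s\spow{q}=\sgn(s)|s|^q$.
We apply this notation to vectors entrywise.

\subsection{Distortion and Duality}

\begin{definition}[Distortion]
The distortion $c_2(X)$ is the least $D$ for which some map $f$ into Euclidean space satisfies $d(x,y)\le\|f(x)-f(y)\|\le D\,d(x,y)$ for all $x,y\in X$.
\end{definition}

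\begin{definition}[Cost]
The cost of a matrix $M\in\R^{X\times X}$ is $\cost(M)=-\frac12\sum_{x,y}M_{xy}\,d(x,y)^2$.
\end{definition}

The cost is linear in $M$.
We have $\cost(\chi_e\chi_e^\top)=d_e^2$, so $\cost(L_G)=\sum_eG_ed_e^2$.
If the entries of $a\in\R^X$ sum to zero and $f$ embeds the support of $a$ isometrically into Euclidean space, then expanding the squared distances gives
\begin{equation}\label{eq:local}
\cost(aa^\top)=\Big\|\sum_x a_xf(x)\Big\|^2\ge0 .
\end{equation}

\begin{fact}[Linial, London and Rabinovich \cite{LLR}]\label{fact:llr}
If $\cost(L_H)\le C\cdot\cost(L_G)$ for all graphs $G,H$ on $X$ with $L_H\preceq L_G$, then $c_2(X)^2\le C$.
\end{fact}

The criterion is usually stated for positive semidefinite matrices $Q$ with zero row sums.
To translate, let $H$ and $G$ be the positive and negative parts of the off-diagonal entries of $Q$, so that $Q=L_G-L_H$.

\section{Embedding Locally Euclidean Metrics}\label{sec:euclid}

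The proof has three ingredients, which we state first.
Fix parameters $\sigma,\gamma\in(0,1)$ and put
\begin{equation}\label{eq:params}
\beta=1-\sigma,\qquad p=\frac{2}{1+\beta}\in(1,2),\qquad
\theta=(1-\gamma)\,\frac{1-\beta^2}{1+\beta^2},\qquad
\eps=\frac{160\,n^\sigma}{\sigma\gamma k}.
\end{equation}
Note that $(2-p)/p=\beta$ and $2(p-1)/p=\sigma$.

\paragraph{Local-to-global positivity}
The first lemma is the only place where we use the local hypothesis.

\begin{lemma}\label{lem:sample}
Let $X$ be $k$-locally Euclidean with $k\ge4$, and let $a=\sum_e\varphi_e\chi_e$ for real numbers $\varphi_e$.
Then
\[
\cost(aa^\top)\ge-\frac5k\Big(\sum_e|\varphi_e|\,d_e\Big)^2 .
\]
\end{lemma}

\paragraph{A sum of squares from heat flow}
Let $\pi$ be a probability measure on $X$ with full support, and let $\Pi$ be the diagonal matrix with entries $\pi(u)$.
Given a symmetric matrix $M$, the \emph{heat flow from $x$} is
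\[
h^x_t=e^{-t\Pi^{-1}M}\,\frac{\one_x}{\pi(x)},\qquad t\ge0 .
\]

\begin{lemma}\label{lem:sos}
If $M\succeq0$, then
$M=2\int_0^\infty\sum_x\pi(x)\,(Mh_t^x)(Mh_t^x)^\top\,dt$.
\end{lemma}

\paragraph{Dissipation in $L_p$}
The third lemma shows that a spectrally small amount of negative weight does not destroy the contractivity of the flow.

\begin{lemma}\label{lem:diss}
Let $M=L_G-L_H$, where $L_H\preceq\theta L_G$.
For every $x$, the heat flow $h_t=h_t^x$ satisfies $\|h_t\|_p\le\|h_0\|_p$ for all $t\ge 0$, and
\[
\int_0^\infty\cE_G\big(h_t\spow{p/2}\big)\,dt\le\frac{\|h_0\|_p^p}{\sigma\gamma}.
\]
\end{lemma}

\paragraph{Putting things together}
We apply Lemma~\ref{lem:sample} to each square in Lemma~\ref{lem:sos}, and bound the total error with Lemma~\ref{lem:diss}.
The outcome is the following inequality, which we then insert into Fact~\ref{fact:llr}.

\begin{proposition}\label{prop:compare}
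Let $X$ be $k$-locally Euclidean with $k\ge4$.
If $L_H\preceq\theta L_G$, then
\[
\cost(L_G)-\cost(L_H)\ge-\eps\,\big(\cost(L_G)+\theta\cost(L_H)\big).
\]
\end{proposition}

\subsection{Local-to-Global Lemma for Flows}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $\ell=\sum_e|\varphi_e|d_e$.
If $\ell=0$ then $a=0$, so assume $\ell>0$.
Choose a pair $e$ with probability $|\varphi_e|d_e/\ell$, and set $Z=\sgn(\varphi_e)\chi_e/d_e$.
Then $\E Z=a/\ell$, and $\cost(ZZ^\top)=1$ always.

Let $S$ be the sum of $r=\lfloor k/2\rfloor$ independent copies of $Z$.
The entries of $S$ sum to zero, and its support has at most $k$ points.
By \eqref{eq:local} and independence,
\[
0\le\E\cost(SS^\top)=r+r(r-1)\,\frac{\cost(aa^\top)}{\ell^2}.
\]
Thus $\cost(aa^\top)\ge-\ell^2/(r-1)$.
Finally, $r-1\ge k/5$ for every integer $k\ge4$.
\end{proof}

\subsection{Heat flow with negative weights}

\begin{proof}[Proof of Lemma~\ref{lem:sos}]
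Let $N=\Pi^{-1/2}M\Pi^{-1/2}\succeq0$.
Since $e^{-t\Pi^{-1}M}=\Pi^{-1/2}e^{-tN}\Pi^{1/2}$, we have
$Mh_t^x=\Pi^{1/2}Ne^{-tN}\one_x/\sqrt{\pi(x)}$.
Therefore
\[
\sum_x\pi(x)(Mh_t^x)(Mh_t^x)^\top=\Pi^{1/2}N^2e^{-2tN}\Pi^{1/2}.
\]
Every eigenvalue $\lambda\ge0$ of $N$ satisfies $2\int_0^\infty\lambda^2e^{-2t\lambda}\,dt=\lambda$.
So twice the integral of the right-hand side is $\Pi^{1/2}N\Pi^{1/2}=M$.
\end{proof}

For Lemma~\ref{lem:diss} we need some inequalities between real numbers.

\begin{claim}\label{claim:scalar}
For $s,s'\in\R$, let
\[
\psi(s,s')=(s-s')\big(s\spow{p-1}-{s'}\spow{p-1}\big),\qquad
\Delta(s,s')=\big(s\spow{p/2}-{s'}\spow{p/2}\big)^2 .
\]
Then
\begin{align}
(1-\beta^2)\,\Delta(s,s')&\le\psi(s,s')\le(1+\beta^2)\,\Delta(s,s'),\label{eq:sv}\\
(s-s')^2&\le4\,\Delta(s,s')\,\max(|s|,|s'|)^{2-p}.\label{eq:mvt}
\end{align}
\end{claim}

\begin{proof}
If $ss'=0$ then $\psi=\Delta$, and \eqref{eq:sv} holds.
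Otherwise, since $\psi$ and $\Delta$ are both homogeneous of degree $p$, we may assume that $|s|=e^{z/p}$ and $|s'|=e^{-z/p}$ for some real $z$.
With $\varsigma=\sgn(ss')$, expanding the products gives
\[
\psi=2\cosh z-2\varsigma\cosh(\beta z),\qquad\Delta=2\cosh z-2\varsigma .
\]
Comparing power series shows that $\cosh(\beta z)-1\le\beta^2(\cosh z-1)$.
Hence
\[
|\psi-\Delta|=2(\cosh(\beta z)-1)\le2\beta^2(\cosh z-1)\le\beta^2\Delta,
\]
which is \eqref{eq:sv}.

For \eqref{eq:mvt}, the function $y\mapsto y\spow{2/p}$ has derivative $\frac2p|y|^{2/p-1}$.
Between $s\spow{p/2}$ and ${s'}\spow{p/2}$, this derivative is at most $2\max(|s|,|s'|)^{1-p/2}$.
Now apply the mean value theorem and square.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:diss}]
Write $g_t=h_t\spow{p/2}$.
As $p>1$, the function $s\mapsto|s|^p$ is continuously differentiable, with derivative $p\,s\spow{p-1}$.
Using $\Pi\frac{d}{dt}h_t=-Mh_t$, we get
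\[
-\frac{d}{dt}\|h_t\|_p^p=p\,\big(h_t\spow{p-1}\big)^\top Mh_t
=p\sum_{e=\{u,v\}}(G_e-H_e)\,\psi\big(h_t(u),h_t(v)\big).
\]
Apply the lower bound in \eqref{eq:sv} to the terms from $G$, and the upper bound to the terms from $H$.
Since $\cE_H(g_t)\le\theta\,\cE_G(g_t)$, the sum is at least
\[
(1-\beta^2)\,\cE_G(g_t)-(1+\beta^2)\,\theta\,\cE_G(g_t)=\gamma(1-\beta^2)\,\cE_G(g_t).
\]
We have $p>1$ and $1-\beta^2\ge\sigma$, so
\[
-\frac{d}{dt}\|h_t\|_p^p\ge\sigma\gamma\,\cE_G(g_t)\ge0 .
\]
Both conclusions follow by integrating.
\end{proof}

\subsection{Comparing two graphs}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $M=L_G-L_H$, which is positive semidefinite because $\theta<1$.
Let
\[
w_e=G_e+\theta H_e,\qquad W=\sum_ew_ed_e^2=\cost(L_G)+\theta\cost(L_H).
\]
We must show that $\cost(M)\ge-\eps W$.
If $W=0$ there is nothing to prove.
Otherwise, delete the points that are isolated in both graphs.
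This preserves the hypotheses and the costs, and leaves at most $n$ points.
On the remaining points,
\[
\pi(u)=\frac1{2W}\sum_{e\ni u}w_ed_e^2
\]
is a probability measure with full support.
We use it to define the heat flow.

Fix $x$, and write $h_t=h^x_t$ and $g_t=h_t\spow{p/2}$.
We have $Mh_t=\sum_e\varphi_e\chi_e$, where $\varphi_e=(G_e-H_e)\,\chi_e^\top h_t$.
Let $\ell_t^x=\sum_e|\varphi_e|d_e$ be the length of this flow.
By the Cauchy-Schwarz inequality, $G_e+H_e\le\sqrt{(G_e+H_e/\theta)\,w_e}$.
Together with \eqref{eq:mvt} and a second use of Cauchy-Schwarz, this gives
\[
(\ell_t^x)^2\le4\Big(\sum_{e=\{u,v\}}\big(G_e+\tfrac1\theta H_e\big)\,\Delta\big(h_t(u),h_t(v)\big)\Big)
\Big(\sum_{e=\{u,v\}}w_ed_e^2\,\max\big(|h_t(u)|,|h_t(v)|\big)^{2-p}\Big).
\]
The first sum equals $\cE_G(g_t)+\frac1\theta\cE_H(g_t)$, which is at most $2\cE_G(g_t)$.
In the second sum, bound each maximum by the sum of its two terms.
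By the definition of $\pi$, the result is
\[
2W\sum_u\pi(u)|h_t(u)|^{2-p}\le2W\|h_t\|_p^{2-p}\le2W\|h_0\|_p^{2-p}.
\]
Here the first inequality is Jensen's, as $2-p\le p$, and the second is Lemma~\ref{lem:diss}.
Thus
\[
(\ell_t^x)^2\le16\,W\,\|h_0\|_p^{2-p}\,\cE_G(g_t).
\]
We integrate using Lemma~\ref{lem:diss} again.
Since $\|h_0\|_p^2=\pi(x)^{-2(p-1)/p}=\pi(x)^{-\sigma}$, we obtain
\begin{equation}\label{eq:length}
\int_0^\infty(\ell^x_t)^2\,dt\le\frac{16\,W}{\sigma\gamma}\,\pi(x)^{-\sigma}.
\end{equation}

Now take the cost of both sides in Lemma~\ref{lem:sos}, and apply Lemma~\ref{lem:sample} and \eqref{eq:length}:
\[
\cost(M)\ge-\frac{10}k\sum_x\pi(x)\int_0^\infty(\ell_t^x)^2\,dt
\ge-\frac{160\,W}{\sigma\gamma k}\sum_x\pi(x)^{1-\sigma}.
\]
By concavity, $\sum_x\pi(x)^{1-\sigma}\le n^\sigma$.
Hence $\cost(M)\ge-\eps W$.
\end{proof}

\subsection{Proof of main theorem}

We first record the bound for general parameters.

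\begin{theorem}[Distortion of Locally Euclidean Metrics]\label{thm:general}
Let $X$ be a $k$-locally Euclidean metric space on $n$ points, with $k\ge4$.
Let $\sigma,\gamma\in(0,1)$, and define $\theta$ and $\eps$ by \eqref{eq:params}.
If $\eps\theta<1$, then
\[
c_2(X)^2\le\frac{1+\eps}{\theta\,(1-\eps\theta)} .
\]
\end{theorem}

\begin{proof}
Suppose $L_H\preceq L_G$.
Proposition~\ref{prop:compare}, applied to the graphs $G$ and $\theta H$, gives
\[
\cost(L_G)-\theta\cost(L_H)\ge-\eps\cost(L_G)-\eps\theta^2\cost(L_H).
\]
Equivalently, $\theta(1-\eps\theta)\cost(L_H)\le(1+\eps)\cost(L_G)$.
Now apply Fact~\ref{fact:llr}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Take $\gamma=\frac12$.
Since $1-\beta^2=\sigma(2-\sigma)$, we have $\sigma/4\le\theta\le\sigma$.

Suppose first that $k\ge\log^2n$, and take $\sigma=\log k/(4\log n)$.
Then $n^\sigma=k^{1/4}$ and $1/\sigma\le4\sqrt k/\log k$, so $\eps\le1280/(k^{1/4}\log k)$.
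For $n$ larger than an absolute constant this is at most $\frac12$, and Theorem~\ref{thm:general} gives
\[
c_2(X)^2\le\frac{12}\sigma=\frac{48\log n}{\log k}.
\]
For bounded $n$ the distortion is bounded, and the claim is trivial.

For the second bound, take $\sigma=1/\log n$.
Then $\eps\le870(\log n)/k$ and $\eps\theta\le870/k$.
If $k\ge1740$, Theorem~\ref{thm:general} gives
\[
c_2(X)^2\le8\log n\,\Big(1+\frac{870\log n}k\Big).
\]
If $k<1740$, the claim is Bourgain's bound $c_2(X)=O(\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Take $k=\lfloor n^\alpha\rfloor$, $\gamma=1/\log n$ and $\sigma=\alpha-2\log\log n/\log n$.
Then $\eps=O_\alpha(1/\log n)$, and $\theta$ tends to $(1-(1-\alpha)^2)/(1+(1-\alpha)^2)$.
Apply Theorem~\ref{thm:general}.
\end{proof}

\section{Locally $\ell_1$ Metrics and Sparsest Cut}\label{sec:l1}

If $d$ has negative type locally, then Theorem~\ref{thm:poly} embeds $\sqrt d$ with constant distortion.
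This need not make $d$ a metric of negative type.
However, the theorem of Chang, Naor and Ren requires only a quasisymmetric embedding.
We use the following consequence of their construction of random zero sets, combined with measured descent \cite{KLMN}.

\begin{theorem}[Chang, Naor and Ren \cite{CNR}]\label{thm:cnr}
For every increasing homeomorphism $\eta$ of $[0,\infty)$ there is a constant $C_\eta$ with the following property.
Let $(X,d)$ be a metric space with $n\ge2$ points, and let $f$ be an injection of $X$ into a Hilbert space such that
\[
\frac{\|f(x)-f(y)\|}{\|f(x)-f(z)\|}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z\in X$.
Then $c_2(X)\le C_\eta\sqrt{\log n}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
The space $(X,\sqrt d)$ is $n^\alpha$-locally Euclidean.
By Theorem~\ref{thm:poly}, there are a constant $D=D(\alpha)$ and a map $f$ into Euclidean space with
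\begin{equation}\label{eq:snow}
\sqrt{d(x,y)}\le\|f(x)-f(y)\|\le D\sqrt{d(x,y)}\qquad\text{for all }x,y\in X.
\end{equation}
This map satisfies the hypothesis of Theorem~\ref{thm:cnr} with $\eta(s)=D\sqrt s$.
Hence $c_2(X,d)=O_\alpha(\sqrt{\log n})$.
Finite subsets of $\ell_2$ embed isometrically into $\ell_1$, which gives the statement for $\ell_1$.
\end{proof}

\subsection{Sherali-Adams for Sparsest Cut}

An instance of Sparsest Cut consists of a capacity graph $G$ and a demand graph $H$ on an $n$-element set $V$.
The goal is to minimize $\cE_G(\one_A)/\cE_H(\one_A)$ over the sets $A\subseteq V$ for which the denominator is positive.

\begin{definition}[Sherali-Adams Relaxation \cite{SA}]
For $k\ge3$, the degree-$k$ relaxation has a nonnegative measure $\mu_S$ on $\{0,1\}^S$ for every $S\subseteq V$ with $|S|\le k$.
Whenever $T\subseteq S$, the measure $\mu_T$ is required to be the marginal of $\mu_S$.
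Let $\rho_e=\rho(u,v)$ be the mass under $\mu_{\{u,v\}}$ of the assignments that separate $u$ from $v$.
The program minimizes $\sum_eG_e\rho_e$ subject to $\sum_eH_e\rho_e=1$.
\end{definition}

This is a linear program of size $n^{O(k)}$.
We leave the common total mass of the measures free, in order to linearize the ratio.

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
Let $\rho$ come from an optimal solution of degree $k=\max(3,\lceil n^\alpha\rceil)$, with value $\nu$.
On each set $S$ of size at most $k$, the measure $\mu_S$ expresses $\rho$ as a nonnegative combination of cut semimetrics.
So $\rho$ satisfies the triangle inequality, and its restriction to $S$ embeds isometrically into $\ell_1$.

Identify points at distance zero and apply Theorem~\ref{thm:l1}.
We obtain an $\ell_1$ semimetric $\rho'$ on $V$ with $\rho\le\rho'\le C\rho$, where $C=O_\alpha(\sqrt{\log n})$.
Write $\rho'(u,v)=\sum_A\lambda_A|\one_A(u)-\one_A(v)|$ with all $\lambda_A\ge0$.
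Then
\[
\sum_A\lambda_A\,\cE_G(\one_A)\le C\nu\qquad\text{and}\qquad\sum_A\lambda_A\,\cE_H(\one_A)\ge1 .
\]
Hence some set $A$ has ratio at most $C\nu$.
\end{proof}

The same relaxation also recovers the spectral lower bound up to a constant factor.
If $L_G\succeq\lambda L_H$, then summing this inequality over the coordinates of the map \eqref{eq:snow} for $\rho$ gives $\nu\ge\lambda/D^2$.
Here $D^2=O(1/\alpha)$ for large $n$.

\appendix

\section{The matching lower bound}\label{app:lower}

This appendix completes the proof of Theorem~\ref{thm:main}.
The construction, an exponentially truncated metric on an expander of large girth, is due to Charikar, Makarychev and Makarychev \cite{CMM}.
We give a short proof of the Euclidean version, based on the standard generating function for non-backtracking walks.

\begin{proposition}\label{prop:lower}
For all $3\le k\le n$ there is a $k$-locally Euclidean metric space $X$ on $n$ points with
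\[
c_2(X)^2=\Omega\left(\frac{\log n}{\log k+\log\log n}\right).
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large.
By \cite{LPS}, there is a $6$-regular graph $\Gamma$ with between $\sqrt n$ and $n$ vertices, second adjacency eigenvalue at most $2\sqrt5$, and girth greater than $2R$ for an integer $R=\Theta(\log n)$.
Add isolated vertices to obtain a set $X$ of $n$ points.
Let $\dist$ be the graph distance, which may be infinite.
Put
\[
m=k^2R,\qquad\mu=\frac{\log(3km^2R)}R,\qquad z=e^{-\mu},
\]
and define
\[
d(x,y)^2=1+\frac1R-z^{\dist(x,y)}\qquad\text{for }x\ne y.
\]

\paragraph{Small subsets are Euclidean.}
Let $K_{xy}=z^{\dist(x,y)}$, and fix $S\subseteq X$ with $|S|\le k$.
It suffices to show that $K+I/R$ is positive semidefinite on $S$, since half of this matrix is then the Gram matrix of an isometric embedding of $S$.
As $k\ge3$, this also shows that $d$ is a metric.

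Let $F$ be the subgraph consisting of $S$ and the shortest paths between those pairs of $S$ that are at distance at most $R$.
It has at most $m$ vertices.
By the girth bound, the non-backtracking walks of length at most $R$ from a given vertex have distinct endpoints, so $F$ contains at most $m$ of them.
Cutting a walk into blocks of length $R$, we see that $F$ contains at most $m^{j+1}$ non-backtracking walks from that vertex with length in $(jR,(j+1)R]$.

Let $A_i$ be the matrix that counts non-backtracking walks of length $i$ in $F$.
Since $mz^R\le\frac12$, the series $B(y)=\sum_{i\ge0}y^iA_i$ converges for all $y\in[0,z]$.
Let $A$ and $D_F$ be the adjacency and degree matrices of $F$.
We have $A_0=I$, $A_1=A$, $A_2=A^2-D_F$, and $A_{i+1}=AA_i-(D_F-I)A_{i-1}$ for $i\ge2$.
These recurrences give
\[
\big(I-yA+y^2(D_F-I)\big)\,B(y)=(1-y^2)I .
\]
So the symmetric matrix $I-yA+y^2(D_F-I)$ is invertible for all $y\in[0,z]$.
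It equals $I$ at $y=0$, and by continuity it is positive definite at $y=z$.
Hence $B(z)$ is positive definite.

For $x,x'\in S$, the graph $F$ contains exactly one non-backtracking walk of length at most $R$ from $x$ to $x'$ if $\dist(x,x')\le R$, namely the shortest path.
Otherwise it contains none.
Therefore
\[
|B(z)_{xx'}-K_{xx'}|\le z^R+\sum_{j\ge1}m^{j+1}z^{jR}\le3m^2z^R=\frac1{kR}.
\]
The restrictions of $B(z)$ and $K$ to $S$ thus differ by at most $1/R$ in operator norm, as required.

\paragraph{The whole space is far from Euclidean.}
Each edge of $\Gamma$ has $d^2\le\mu+1/R\le2\mu$.
By the girth bound, a ball of radius $R$ in $\Gamma$ has at least five times as many vertices as a ball of radius $R-1$.
So at least $\frac45$ of the ordered pairs of vertices of $\Gamma$ have $\dist\ge R$, and these pairs have $d^2\ge1-z^R\ge\frac23$.

The normalized spectral gap of $\Gamma$ is at least $1-\sqrt5/3>\frac14$.
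Hence every map $f$ into Euclidean space satisfies
\[
\E_{x,y}\|f(x)-f(y)\|^2\le4\,\E_{x\sim y}\|f(x)-f(y)\|^2,
\]
where the averages are over independent vertices of $\Gamma$ and over edges of $\Gamma$, respectively.
For an optimal embedding this gives $\frac8{15}\le8\mu\,c_2(X)^2$.
Finally, $\mu=O\big((\log k+\log\log n)/\log n\big)$.
\end{proof}

When $k\ge\log^2n$, the term $\log\log n$ is absorbed by $\log k$, so Proposition~\ref{prop:lower} matches the upper bound in Theorem~\ref{thm:main}.

\end{document}
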